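\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,sectsty}
\usepackage{hyperref}
\allsectionsfont{\centering}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{corA}[theoA]{Corollary}

\def\G{{\mathbf G}}\def\H{{\mathbf H}}\def\K{{\mathbf K}}\def\L{{\mathbf L}}
\def\M{{\mathbf M}}\def\P{{\mathbf P}}\def\T{{\mathbf T}}\def\U{{\mathbf U}}
\def\bS{{\mathbf S}}\def\R{{\mathbf R}}\def\sR{{}^*\mathbf{R}}
\def\hR{\widehat{\mathbf R}}\def\shR{{}^*\widehat{\mathbf R}}
\def\C{{\mathbf C}}\def\N{{\mathbf N}}\def\Z{{\mathbf Z}}
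\def\E{{\mathcal E}}\def\CL{{\mathcal L}}\def\CP{{\mathcal P}}
\def\irr{{\rm Irr}}\def\bl{{\rm bl}}
\newcommand{\wh}[1]{\widehat{#1}}

\title{\bf Uniqueness of $e$-cuspidal pairs and the generalised Webb conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rossi attached a simplicial complex to each positive integer $e$ and each irreducible character of a finite reductive group. Generalising Webb's conjecture, he asked whether its orbit space is contractible, and he reduced this question to the uniqueness of $e$-cuspidal pairs up to conjugation. We prove this uniqueness for every connected reductive group over every finite field and for every $e$. It follows that the $e$-Harish-Chandra series always partition the irreducible characters, and that the orbit space is a cone whenever it is non-empty. We also prove the conjecture of Cabanes and Enguehard that $e$-cuspidality is equivalent to $e$-Jordan-cuspidality, and we express the multiplicities in the Lusztig induction of any $e$-cuspidal pair in terms of degree polynomials.
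\end{abstract}

\section{Introduction}

Let $G$ be a finite group of order divisible by a prime $\ell$. The chains of non-trivial $\ell$-subgroups of $G$ form the Brown complex, on which $G$ acts by conjugation. Webb \cite{Web87} predicted that the orbit space of this action is contractible. This was established by Symonds \cite{Sym98}, and a Morse theoretic proof was later found by Bux \cite{Bux99}.

Now let $\G$ be a connected reductive group with a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure. Given a positive integer $e$ and $\chi\in\irr(\G^F)$, Rossi \cite{RosW} considered the order complex $\Delta(\CL_e^\star(\chi))$ of the poset of $e$-pairs lying strictly below $(\G,\chi)$ (see Definition \ref{def:complex}). For the trivial character and suitable $\ell$, this complex is equivariantly homotopy equivalent to the Brown complex \cite[Corollary 2.4]{RosW}. The main theorem of \cite{RosW} asserts that $\Delta(\CL_e^\star(\chi))/\G^F$ is contractible provided that a condition called ($e$-HC-conj), the uniqueness of $e$-cuspidal pairs up to conjugation, holds below $\chi$. Our first result removes this hypothesis and sharpens the conclusion. The $e$-cuspidal characters have to be left out, since their complex is empty.

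\begin{theoA}\label{thm:A}
Let $\G^F$ be a finite reductive group, let $e$ be a positive integer, and suppose that $\chi\in\irr(\G^F)$ is not $e$-cuspidal. Then $\Delta(\CL_e^\star(\chi))/\G^F$ is homeomorphic to a cone. In particular, it is contractible.
\end{theoA}

By \cite[Theorem C]{RosW}, such a statement cannot be obtained without proving ($e$-HC-conj) itself. This condition is classical for $e=1$. For unipotent characters it is a theorem of Brou\'e, Malle and Michel \cite[Theorem 3.2]{BMM93}, proved case by case. For groups with connected centre, many further cases follow from the compatibility of Jordan decomposition with Lusztig induction (see \cite[Section 4.7]{GM20}, \cite{RosI} and \cite{KM23}). The other known cases involve a prime $\ell$ modulo which $q$ has order $e$, or particular series of exceptional groups (see \cite{CE99}, \cite{Eng13}, \cite{KM13} and \cite{Hol22}). Notably, \cite[Proposition 4.10]{Ros24} covers all characters if there is such a prime $\ell\geq5$ that is good for $\G$ and satisfies a condition on the centres of $\G$ and of its dual. There is no such prime, whatever the group, when $(q,e)=(2,6)$, or when $e=2$ and $q+1=2^a3^b$. Nor is there one for ${\rm SU}_n(q)$ when $e=2$ and $q+1$ divides $n$, or for ${\bf E}_8(q)$ when $e=4$ and $q\in\{2,3,7\}$. We settle the general case.

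\begin{theoA}\label{thm:B}
Let $\G^F$ be a finite reductive group, $e$ a positive integer and $\chi\in\irr(\G^F)$.
\begin{enumerate}
\item The $e$-cuspidal pairs $(\L,\lambda)$ with $(\L,\lambda)\ll_e(\G,\chi)$ form a single $\G^F$-conjugacy class.
\item For each of these pairs, $\chi$ is a constituent of $\R_\L^\G(\lambda)$.
\end{enumerate}
Consequently {\rm($e$-HC-conj)} always holds, and $\irr(\G^F)$ is the disjoint union of the $e$-Harish-Chandra series $\E(\G^F,(\L,\lambda))$, where $(\L,\lambda)$ runs over the $e$-cuspidal pairs up to $\G^F$-conjugation.
\end{theoA}

Cabanes and Enguehard made two related conjectures in \cite[1.11]{CE99}. One is that the relation $\leq_e$ is transitive. Part (ii) above proves this when the lowest pair is $e$-cuspidal; we do not prove it for arbitrary pairs. The other is that $e$-cuspidality can be read off from the Jordan decomposition of a character (see \cite[Section 2.1 and Section 4]{KM15} for partial results). We prove this in full.

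\begin{theoA}\label{thm:C}
An irreducible character of a finite reductive group $\G^F$ is $e$-cuspidal if and only if it is $e$-Jordan-cuspidal.
\end{theoA}

Our method also determines the multiplicities in Theorem \ref{thm:B} (ii). Write $D_\chi$ for the degree polynomial of $\chi$, write $P_\G$ for the order polynomial of $(\G,F)$ with its power of $x$ removed, and set $W_\G(\L,\lambda)=\N_{\G^F}(\L,\lambda)/\L^F$. For unipotent characters the following formula goes back to \cite[Section 5]{BMM93}.

\begin{theoA}\label{thm:D}
Let $(\L,\lambda)$ be an $e$-cuspidal pair of $(\G,F)$, let $\chi\in\E(\G^F,(\L,\lambda))$, and let $\zeta\in\mathbb C$ be a primitive $e$-th root of unity. Then $P_\L D_\chi/(P_\G D_\lambda)$ has neither a zero nor a pole at $\zeta$, and
\[\left\langle\R_\L^\G(\lambda),\chi\right\rangle=\varepsilon_\G\varepsilon_\L\,|W_\G(\L,\lambda)|\cdot\frac{P_\L D_\chi}{P_\G D_\lambda}(\zeta).\]
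\end{theoA}

Finally, the size of each series is governed by the blockwise Alperin weight conjecture. A proof of that conjecture has been announced in the preprint \cite{OAI26}. We keep it as a hypothesis in the next statement, and use it nowhere else. The resulting equality is the one predicted by \cite[Parametrisation B]{Ros24}.

\begin{corA}\label{cor:E}
Assume the blockwise Alperin weight conjecture for the blocks with abelian defect groups of the groups $\G^{F^r}$, $r\geq1$. Then $|\E(\G^F,(\L,\lambda))|=|\irr(\N_\G(\L)^F\mid\lambda)|$ for every $e$-cuspidal pair $(\L,\lambda)$ of $(\G,F)$.
\end{corA}

Our strategy is to create the missing prime. If $r$ is a large prime, then $q^r$ has order $e$ modulo some prime $\ell>r$. The Glauberman correspondence embeds $\irr(\G^F)$ into $\irr(\G^{F^r})$, and there $e$-cuspidal pairs become maximal Brauer pairs of $\ell$-blocks. The comparison of Lusztig induction over the two fields comes from Digne \cite{Dig99}. Its form for the Glauberman correspondence is due to Cotner \cite{CotM}, who used it to prove the Mackey formula. The idea of extending the field in order to gain elements of large prime order also appears in Cotner's work \cite{CotF} on the local Langlands correspondence. The block theory at large primes follows the lines of \cite{BMM93} and \cite{CE99}. What is new here is the descent of generalised Harish-Chandra theory along the Glauberman correspondence.

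We prove the versions of these tools that we need. As a result, the proofs of Theorems \ref{thm:A} and \ref{thm:B} involve no case analysis, even for unipotent characters, and use neither Jordan decomposition nor the general Mackey formula. They are also independent of Eteve's recent results on categorical Jordan decomposition \cite{EteJ} and on the cohomology of Deligne--Lusztig varieties attached to roots of the full twist \cite{EteD}.

Section \ref{sec:DL} fixes notation and lists the facts from Deligne--Lusztig theory that we use. Section \ref{sec:large} treats generalised Harish-Chandra theory in the presence of a large prime, and Section \ref{sec:base} compares $\G^F$ with $\G^{F^r}$. In Section \ref{sec:cone} we give an elementary criterion for an orbit space to be a cone. The results stated above are proved in Section \ref{sec:proofs}.

\section{Deligne--Lusztig theory and the poset of \texorpdfstring{$e$}{e}-pairs}\label{sec:DL}

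Throughout, $\G$ is a connected reductive group over $\overline{\mathbb F}_p$, $F$ is the Frobenius endomorphism of an $\mathbb F_q$-structure on $\G$, and $e\geq1$. Let $W$ be the Weyl group of a maximally split maximal torus $\T_0$. For $w\in W$, fix an $F$-stable maximal torus $\T_w$ of type $w$. As usual, $\varepsilon_\G=\varepsilon_{\T_0}$ is $-1$ raised to the $\mathbb F_q$-rank of $\G$.

If $\bS$ is an $F$-stable torus, then $F$ acts on its character group $X(\bS)$ as $q\phi_\bS$, where $\phi_\bS$ has finite order. The characteristic polynomial $P_\bS$ of $\phi_\bS$ satisfies $|\bS^F|=P_\bS(q)$. The \emph{Sylow $e$-torus} $\bS_e$ is the unique $F$-stable subtorus whose polynomial is the largest power of the cyclotomic polynomial $\Phi_e$ dividing $P_\bS$. Let $P_\G$ be the least common multiple of the $P_{\T_w}$. By the generic Sylow theorems \cite[Theorem 3.4]{BM92}, this is the polynomial of the introduction, so that $|\G^F|_{p'}=P_\G(q)$.

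An $F$-stable Levi subgroup $\L$ is \emph{$e$-split} if $\L=\C_\G(\Z^\circ(\L)_e)$, or equivalently if $\L=\C_\G(\bS_e)$ for some $F$-stable torus $\bS$. In that case, the $e$-split Levi subgroups of $\L$ are those of $\G$ that lie in $\L$.

Let $\L$ be an $F$-stable Levi complement of a parabolic subgroup $\P$ with unipotent radical $\U$. The group $\G^F\times\L^F$ acts on $Y=\{y\in\G\mid y^{-1}F(y)\in\U\}$ by $(g,l)y=gyl^{-1}$. Let $\Lambda$ be the Lefschetz character of this action, that is, the alternating sum of the characters of the cohomology groups with compact support. Lusztig induction $\R_\L^\G$ and its adjoint $\sR_\L^\G$ are determined by
\begin{equation}\label{eq:Lef}
\langle\R_\L^\G(\lambda),\chi\rangle=\langle\lambda,\sR_\L^\G(\chi)\rangle=\langle\Lambda,\chi\otimes\overline\lambda\rangle\qquad(\lambda\in\irr(\L^F),\ \chi\in\irr(\G^F)).
\end{equation}
These maps do not depend on $\P$ by \cite[Theorem 8.7.2]{GRV26}, but we shall not need this: our statements hold for every choice of $\P$.

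For a prime $\ell\neq p$ and a class function $f$, let $f^0$ be the function that agrees with $f$ on $\ell$-regular elements and vanishes elsewhere. Let $\E(\G^F,\ell')$ be the set of irreducible constituents of the characters $\R_\T^\G(\theta)$, where $\T$ is an $F$-stable maximal torus and $\theta\in\irr(\T^F)$ has order prime to $\ell$. We use the following standard facts. The first four are in \cite[Chapters 11--13]{DM91}. The last follows from the compatibility of Lusztig induction with Lusztig series \cite[Th\'eor\`eme 11.10]{Bon06} and with central characters.

\begin{enumerate}[label=(R\arabic*)]
\item Lusztig induction is transitive, and $\R_\T^\G$ does not depend on the Borel subgroup. Every irreducible character occurs in some $\R_\T^\G(\theta)$. Moreover, $\langle\R_\T^\G(\theta),\R_\T^\G(\theta')\rangle$ is the number of elements of $\N_\G(\T)^F/\T^F$ sending $\theta$ to $\theta'$.
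\item We have $\R_\L^\G(\lambda)(1)=\varepsilon_\G\varepsilon_\L|\G^F:\L^F|_{p'}\lambda(1)$. Since the regular character is uniform, we also have $\chi(1)=D_\chi(q)$, where the \emph{degree polynomial} of $\chi$ is
\[D_\chi=\frac1{|W|}\sum_{w\in W}\varepsilon_\G\varepsilon_{\T_w}\,\sR_{\T_w}^\G(\chi)(1)\,\frac{P_\G}{P_{\T_w}}\in\mathbb Q[x].\]
\item If the semisimple part $s$ of $y\in\L^F$ satisfies $\C_\G^\circ(s)\leq\L$, then $\sR_\L^\G(\chi)(y)=\chi(y)$.
\item We have $\R_\L^\G(\lambda^0)=\R_\L^\G(\lambda)^0$.
\item If $\chi$ occurs in $\R_\L^\G(\lambda)$, then $\chi\in\E(\G^F,\ell')$ if and only if $\lambda\in\E(\L^F,\ell')$. The $\ell$-elements of $\Z(\G)^F$ lie in the kernel of every character in $\E(\G^F,\ell')$.
\end{enumerate}

An \emph{$e$-pair} $(\L,\lambda)$ consists of an $e$-split Levi subgroup $\L$ and a character $\lambda\in\irr(\L^F)$. We write $(\L,\lambda)\leq_e(\M,\mu)$ if $\L\leq\M$ and $\mu$ occurs in $\R_\L^\M(\lambda)$ for some choice of parabolic subgroup. The transitive closure $\ll_e$ of this relation is a partial order on the finite set of $e$-pairs.

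A character $\chi\in\irr(\G^F)$ is \emph{$e$-cuspidal} if $\sR_\L^\G(\chi)=0$ for all $e$-split $\L<\G$ and all choices of parabolic subgroup. The minimal elements for $\ll_e$ are therefore the \emph{$e$-cuspidal pairs}, namely the $e$-pairs $(\L,\lambda)$ with $\lambda$ $e$-cuspidal. The \emph{$e$-Harish-Chandra series} $\E(\G^F,(\L,\lambda))$ of such a pair is the set of irreducible constituents of $\R_\L^\G(\lambda)$. The condition ($e$-HC-conj) for $\chi$ says that any two $e$-cuspidal pairs whose series contain $\chi$ are $\G^F$-conjugate.

\begin{defin}[{\cite[Definition 2.1]{RosW}}]\label{def:complex}
For $\chi\in\irr(\G^F)$, let $\CL_e^\star(\chi)$ be the $\G^F$-poset of all $e$-pairs $(\L,\lambda)\ll_e(\G,\chi)$ with $\L\neq\G$. Its order complex is denoted by $\Delta(\CL_e^\star(\chi))$.
\end{defin}

We also need the \emph{uniform criterion} of Cabanes and Enguehard:
\begin{equation}\tag{U}
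\sR_\T^\G(\chi)=0\ \text{ for every $F$-stable maximal torus $\T$ with }\T_e\not\leq\Z(\G).
\end{equation}
Every $e$-cuspidal character satisfies (U), because $\sR_\T^\G$ factors through the proper $e$-split Levi subgroup $\C_\G(\T_e)$. A character $\chi$ in the Lusztig series of $s\in\G^{*F}$ is called \emph{$e$-Jordan-cuspidal} if $\Z^\circ(\C^\circ_{\G^*}(s))_e=\Z^\circ(\G^*)_e$ and the unipotent characters of $\C^\circ_{\G^*}(s)^F$ attached to $\chi$ by Jordan decomposition are $e$-cuspidal. By \cite[Proposition 1.10]{CE99} (see also \cite[Section 2.1]{KM15}), $\chi$ is $e$-Jordan-cuspidal if and only if it satisfies (U).

\section{Generalised Harish-Chandra theory at large primes}\label{sec:large}

The qualitative results of this section are special cases of results in \cite{CE99} and \cite[Section 4]{Ros24}. For the primes considered here they have short proofs, which also give the bound and the congruence needed later.

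\begin{defin}\label{def:large}
A prime $\ell\neq p$ is \emph{very large} for $(\G,F,e)$ if $q$ has order $e$ modulo $\ell$, if $\ell>|W|$, and if the following hold for every $F$-stable maximal torus $\T$: the order of $\phi_\T$ is prime to $\ell$, and $X(\T)/\mathbb Z\Psi$ has no $\ell$-torsion for any set $\Psi$ of roots.
\end{defin}

This property passes to $F$-stable Levi subgroups. In this section we assume that $\ell$ is very large, and blocks are taken with respect to $\ell$. For an $e$-split Levi subgroup $\L$, let $Z_\L$ be the Sylow $\ell$-subgroup of $\Z(\L)^F$.

\begin{lem}\label{lem:regular}
\begin{enumerate}
\item If $\bS\leq\G$ is an $F$-stable torus, then $|\bS^F|_\ell=|\bS_e^F|_\ell$. The Sylow $\ell$-subgroups of $\G^F$ are abelian.
\item Let $\L$ be $e$-split and let $t\in\L^F$ be an $\ell$-element. Then $\C_\G(zt)\leq\L$ for more than half of the elements $z\in Z_\L$. In particular, $\L=\C_\G(Z_\L)$.
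\end{enumerate}
\end{lem}

\begin{proof}
If $\Phi_d$ divides $P_\bS$ or $P_\G$, then $\ell\nmid d$, and so $\ell$ divides $\Phi_d(q)$ only when $d=e$. This gives the first claim. It also shows that $\T_w^F$ contains a Sylow $\ell$-subgroup of $\G^F$ when the multiplicity of $\Phi_e$ in $P_{\T_w}$ is maximal.

For (ii), take an $F$-stable maximal torus $\T$ of $\L$ containing $t$. Let $\K\leq\T$ be the intersection of the kernels of all roots of $\G$ that are trivial on $Z_\L$. Then $\K$ is $F$-stable and $Z_\L\leq\K\leq\Z(\L)$. By Definition \ref{def:large}, the order of $\K/\K^\circ$ is prime to $\ell$, whence $Z_\L\leq\K^\circ\leq\Z^\circ(\L)$. By (i), the Sylow $e$-tori of $\K^\circ$ and $\Z^\circ(\L)$ have the same dimension, so they are equal. Thus a root that is trivial on $Z_\L$ is trivial on $\Z^\circ(\L)_e$, and is therefore a root of $\L$.

It follows that, for a root $\alpha$ of $\G$ that is not a root of $\L$, the equation $\alpha(zt)=1$ has at most $|Z_\L|/\ell$ solutions $z\in Z_\L$. The number of pairs $\pm\alpha$ is at most the number of reflections in $W$, which is at most $|W|/2<\ell/2$. Hence $\C_\G^\circ(zt)\leq\L$ for more than half of the elements $z$. Finally, the component group of $\C_\G(zt)$ is a section of $W$ and is an $\ell$-group \cite[Proposition 13.16]{CE04}, so it is trivial.
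\end{proof}

Let $\chi\in\E(\G^F,\ell')$ and let $\L$ be $e$-split. By (R5), every constituent of $\sR_\L^\G(\chi)$ is constant on the cosets of $Z_\L$. Together with (R3), this gives
\begin{equation}\label{eq:value}
\sR_\L^\G(\chi)(y)=\chi(zy)\qquad\text{for $y\in\L^F$ and $z\in Z_\L$ with }\C_\G(zy_\ell)\leq\L,
\end{equation}
where $y_\ell$ is the $\ell$-part of $y$. By Lemma \ref{lem:regular}, such a $z$ exists for every $y$. In particular, $\sR_\L^\G(\chi)$ does not depend on the parabolic subgroup. By adjunction and (R5), neither does $\R_\L^\G(\lambda)$ for $\lambda\in\E(\L^F,\ell')$.

\begin{lem}\label{lem:central}
For $\chi\in\E(\G^F,\ell')$ the following are equivalent:
\begin{enumerate}
\item $\chi$ is $e$-cuspidal;
\item $\chi$ satisfies {\rm(U)};
\item $\chi$ has $\ell$-defect zero as a character of $\G^F/Z_\G$.
\end{enumerate}
\end{lem}

\begin{proof}
We have seen that (i) implies (ii). Assume (ii). If $\sR_{\T_w}^\G(\chi)\neq0$, then $|\T_w^F|_\ell=|Z_\G|$ by Lemma \ref{lem:regular} (i). As $\ell\nmid|W|$, the formula for $\chi(1)$ in (R2) shows that $|\G^F:Z_\G|_\ell$ divides $\chi(1)$, which is (iii). If (iii) holds, then $\chi$ vanishes on all elements whose $\ell$-part is not in $Z_\G$. For $\L<\G$, the element $zy$ in \eqref{eq:value} is of this kind, and (i) follows.
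\end{proof}

We write $\bl(\chi)$ for the block containing $\chi$. Recall that block induction is transitive: if $c$ is a block of a subgroup of $H\leq G$ and $c^H$ is defined, then $c^G$ is defined if and only if $(c^H)^G$ is, and then the two agree.

\begin{lem}\label{lem:blocks}
Let $\L$ be $e$-split, $\lambda\in\E(\L^F,\ell')$, and $\chi$ a constituent of $\R_\L^\G(\lambda)$. Then $\bl(\lambda)^{\G^F}=\bl(\chi)$.
\end{lem}

\begin{proof}
By (R5) we have $\chi\in\E(\G^F,\ell')$. Set $b=\bl(\lambda)$ and $f=\sR_\L^\G(\chi)$. The $b$-part $f_b$ of $f$ is non-zero, say $f_b(y)\neq0$. Choose $z\in Z_\L$ such that $t=zy_\ell$ satisfies $\C_\G(t)\leq\L$, and put $C=\C_{\G^F}(t)=\C_{\L^F}(t)$.

For a class function $h$ on $H\in\{\L^F,\G^F\}$, let $d^th$ be the function $u\mapsto h(tu)$ on the $\ell$-regular elements of $C$. Brauer's second main theorem \cite[Chapter 5]{Nav98} states that, for every block $B$ of $H$, the function $d^t(h_B)$ is the sum of the parts $(d^th)_c$ over the blocks $c$ of $C$ with $c^H=B$.

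Now $d^t(f_b)(y_{\ell'})=f_b(zy)=f_b(y)\neq0$. So there is a block $c$ of $C$ with $c^{\L^F}=b$ and $(d^tf)_c\neq0$. By (R3) we have $d^tf=d^t\chi$, and therefore $c^{\G^F}=\bl(\chi)$. The claim follows by transitivity.
\end{proof}

\begin{prop}\label{prop:large}
Let $\chi\in\E(\G^F,\ell')$ and $B=\bl(\chi)$, and let $(\L,\lambda)\ll_e(\G,\chi)$ be an $e$-cuspidal pair. For $\psi\in\irr(\G^F)$ set $m_\psi=\langle\R_\L^\G(\lambda),\psi\rangle$.
\begin{enumerate}
\item The pair $(Z_\L,\bl(\lambda))$ is a maximal $B$-Brauer pair, and $\lambda$ is the only irreducible character of $\bl(\lambda)$ with $Z_\L$ in its kernel. Every $e$-cuspidal pair $(\L',\lambda')\ll_e(\G,\chi)$ is $\G^F$-conjugate to $(\L,\lambda)$.
\item The constituents of $\R_\L^\G(\lambda)$ are exactly the characters $\psi\in\irr(B)\cap\E(\G^F,\ell')$. For these $\psi$, the numbers $|\G^F:Z_\L|\,m_\psi/\psi(1)$ are integers prime to $\ell$, all congruent modulo $\ell$.
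\item We have $0<m_\chi^2\leq2|W|$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $Z=Z_\L$ and $b=\bl(\lambda)$. Applying (R5) and Lemma \ref{lem:blocks} along a chain from $(\L,\lambda)$ to $(\G,\chi)$, we get $\lambda\in\E(\L^F,\ell')$ and $b^{\G^F}=B$. Since $\C_{\G^F}(Z)=\L^F$, this means that $(Z,b)$ is a $B$-Brauer pair. By Lemma \ref{lem:central}, $\lambda$ has defect zero as a character of $\L^F/Z$. As $Z$ is a central $\ell$-subgroup of $\L^F$, it follows from \cite[Theorem 9.10]{Nav98} that $b$ has defect group $Z$ and that $\lambda$ is its only irreducible character with $Z$ in the kernel.

Let $(D,b_D)$ be a maximal $B$-Brauer pair containing $(Z,b)$. The group $D$ is abelian, so $D\leq\L^F$ and ${\rm Br}_D(b)\neq0$. Hence $D=Z$. Maximal $B$-Brauer pairs are $\G^F$-conjugate \cite{AB79}, and $(Z,b)$ determines both $\L=\C_\G(Z)$ and $\lambda$. This proves (i).

For (ii) we use a classical argument of Brauer. The character $\lambda$ is constant on the cosets of $Z$ and vanishes on elements whose $\ell$-part is not in $Z$. Therefore
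\begin{equation}\label{eq:average}
\langle f,\lambda^0\rangle=\langle f,\lambda\rangle/|Z|
\end{equation}
for every class function $f$ on $\L^F$ that is constant on the cosets of $Z$. Set $\rho=\R_\L^\G(\lambda)$ and $I=\irr(B)\cap\E(\G^F,\ell')$. All constituents of $\rho$ lie in $I$, by (R5) and Lemma \ref{lem:blocks}. For $\psi\in I$, (R4) and \eqref{eq:average} give $\langle\psi,\rho^0\rangle=\langle\sR_\L^\G(\psi),\lambda^0\rangle=m_\psi/|Z|$.

The element $a=\sum_{g\in\G^F}\rho^0(g^{-1})g$ is central in the group algebra, and its coefficients are algebraic integers. The central character of $\psi\in I$ takes on it the value
\[\omega_\psi(a)=\frac{|\G^F|\langle\psi,\rho^0\rangle}{\psi(1)}=\frac{|\G^F:Z|\,m_\psi}{\psi(1)}.\]
These numbers are rational algebraic integers, and they are congruent modulo $\ell$ because $I\subseteq\irr(B)$. By (R2), the $\ell$-part of $\rho(1)=\sum_{\psi\in I}m_\psi\psi(1)$ is $|\G^F:Z|_\ell$. This number divides each $\psi(1)$, since $Z$ is a defect group of $B$. So some $\psi\in I$ satisfies $\ell\nmid m_\psi$ and $\psi(1)_\ell=|\G^F:Z|_\ell$. Then $\omega_\psi(a)$ is prime to $\ell$ for this $\psi$, and hence for all $\psi\in I$. This proves (ii), and shows that $m_\chi\neq0$.

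For the upper bound in (iii), let $f=\sR_\L^\G(\chi)$ and let $z\in Z$ satisfy $\C_\G(z)=\L$. By \eqref{eq:value}, the elements of $\G^F$ whose $\ell$-part is conjugate to $z$ contribute $\langle f^0,f^0\rangle$ to $\langle\chi,\chi\rangle$. The Cauchy--Schwarz inequality and \eqref{eq:average} yield
\[\langle f^0,f^0\rangle\geq\frac{|\langle f,\lambda^0\rangle|^2}{\langle\lambda,\lambda^0\rangle}=\frac{m_\chi^2}{|Z|}.\]
There are more than $|Z|/2$ such elements $z$. Two of them can only be conjugate under $\N_\G(\L)^F$, and $|\N_\G(\L)^F:\L^F|\leq|W|$. Thus they meet at least $|Z|/(2|W|)$ conjugacy classes of $\G^F$, and $1=\langle\chi,\chi\rangle\geq m_\chi^2/(2|W|)$.
\end{proof}

\section{Base change and the Glauberman correspondence}\label{sec:base}

We return to an arbitrary triple $(\G,F,e)$. The group $\G$ has finitely many $F$-stable Levi subgroups, and each is a Levi complement of finitely many parabolic subgroups. Fix $n\geq1$ such that $\phi_\T^n=1$ for all $F$-stable maximal tori $\T$.

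\begin{defin}\label{def:admissible}
A prime $r$ is \emph{admissible} if
\begin{enumerate}
\item $r\equiv1\pmod n$;
\item $r$ exceeds $6$, $p$, $|\G^F|$, and the order of the torsion subgroup of $X(\T_0)/\mathbb Z\Psi$ for every set $\Psi$ of roots;
\item $r>2|W|+|\langle\R_\L^\M(\lambda),\mu\rangle|$ for all $F$-stable Levi subgroups $\L\leq\M$ of $\G$, all choices of parabolic subgroup, and all $\lambda\in\irr(\L^F)$ and $\mu\in\irr(\M^F)$.
\end{enumerate}
\end{defin}

By Dirichlet's theorem there are infinitely many admissible primes. Fix one of them, $r$. As $er>6$, Zsigmondy's theorem provides a prime $\ell$ modulo which $q$ has order $er$. Note that $\ell>r$. The conditions on $r$ pass to $F$-stable Levi subgroups, so all results of this section apply to these subgroups with the same $r$ and $\ell$.

\begin{lem}\label{lem:tori}
\begin{enumerate}
\item For an $F$-stable torus $\bS\leq\G$, the data $P_\bS$, $\bS_e$ and $\varepsilon_\bS$ are the same for $F$ and for $F^r$. In particular, $e$-split Levi subgroups of $(\G,F)$ are $e$-split in $(\G,F^r)$.
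\item The torus $\T_w$ has type $w$ also with respect to $F^r$. In particular, every $F^r$-stable maximal torus is $\G^{F^r}$-conjugate to some $\T_w$, and $P_\G$ and $\varepsilon_\G$ are the same for $F$ and for $F^r$.
\item The prime $\ell$ is very large for $(\G,F^r,e)$ and does not divide $|\G^F|$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\bS$ lies in an $F$-stable maximal torus, $\phi_\bS^n=1$. Hence $F^r$ acts on $X(\bS)$ as $q^r\phi_\bS$, and (i) follows. The type of $\T_w$ with respect to $F^r$ is $w'=wF(w)\cdots F^{r-1}(w)$, and $w'F^r=(wF)^r$ on $\T_0$. On the cocharacter group of $\T_0$, both $q^{-1}F$ and $q^{-1}wF$ have order dividing $n$, so each equals its $r$-th power. This gives $w'=w$ and proves (ii). Finally, $q^r$ has order $e$ modulo $\ell$. The rest of (iii) follows from (ii), Definition \ref{def:admissible} and the inequalities $\ell>r>n$.
\end{proof}

The endomorphism $F$ induces an automorphism $\sigma$ of $\G^{F^r}$ with $\sigma^r=1$ and with fixed points $\G^F$. Counting orbits gives $|\G^{F^r}|\equiv|\G^F|\pmod r$, so $r\nmid|\G^{F^r}|$. We may therefore use the following results of Glauberman \cite[Chapter 13]{Isa76}. They hold for any automorphism $\sigma$ with $\sigma^r=1$ of a finite group $\wh\Gamma$ of order prime to $r$, with group of fixed points $\Gamma$.

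\begin{enumerate}[label=(G\arabic*)]
\item There is a bijection $\xi\mapsto\wh\xi$ from $\irr(\Gamma)$ to the set of $\sigma$-invariant characters in $\irr(\wh\Gamma)$. It is characterised by the existence of signs $\delta_\xi$ such that $\wh\xi|_\Gamma\equiv\delta_\xi\xi$ modulo $r\mathbb Z\irr(\Gamma)$.
\item If $\wh\Gamma\rtimes\langle\sigma\rangle$ acts on a set on which $\wh\Gamma$ is transitive, then any two $\sigma$-fixed points are $\Gamma$-conjugate.
\end{enumerate}

The characterisation in (G1) shows that the bijection is compatible with direct products, complex conjugation and $\sigma$-equivariant isomorphisms, and that $\delta_\xi=1$ when $\wh\Gamma$ is abelian.

We denote by $\hR$ and $\shR$ the Lusztig maps relative to $F^r$. From now on, $Z_\L$ is the Sylow $\ell$-subgroup of $\Z(\L)^{F^r}$. For $F$-stable $\L$, the morphism $F$ maps the variety attached to $(\P,F^r)$ bijectively onto the one attached to $(F(\P),F^r)$. Hence $\sigma$ commutes with $\hR_\L^\G$ and $\shR_\L^\G$ wherever these do not depend on the parabolic subgroup. This applies to maximal tori, and by \eqref{eq:value} to characters in $\ell'$-series when $\L$ is $e$-split.

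The next result is a weak form of \cite[Theorem 1.2]{CotM}, and its proof uses restriction of scalars as in \cite{Dig99} and \cite{CotM}. Formula \eqref{eq:value} replaces the appeal made there to independence of the parabolic subgroup.

\begin{prop}\label{prop:congruence}
Let $\chi\in\irr(\G^F)$. Then $\wh\chi\in\E(\G^{F^r},\ell')$. If $\L$ is an $F$-stable maximal torus or an $e$-split Levi subgroup of $(\G,F)$, and $\lambda\in\irr(\L^F)$, then
\[\langle\hR_\L^\G(\wh\lambda),\wh\chi\rangle\equiv\delta_\lambda\delta_\chi\langle\R_\L^\G(\lambda),\chi\rangle\pmod r.\]
The two sides are equal if the left-hand side has absolute value at most $2|W|$.
\end{prop}

\begin{proof}
The last assertion follows from the congruence and Definition \ref{def:admissible} (iii). To prove the others, let $\H=\G^r$ and define
\[F'(g_1,\dots,g_r)=(F(g_r),F(g_1),\dots,F(g_{r-1})),\qquad\tau(g_1,\dots,g_r)=(g_2,\dots,g_r,g_1).\]
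Then $F'$ is a Frobenius endomorphism of $\H$ commuting with $\tau$. We identify $\G^{F^r}$ with $\H^{F'}$ through $g\mapsto(F(g),\dots,F^r(g))$, so that $\tau$ induces $\sigma$. Let $\P=\L\U$ be the parabolic subgroup defining $\R_\L^\G$, and let $Y$ and $\Lambda$ be as in Section \ref{sec:DL}. Let $Y'$, $\Lambda'$ and $\R'$ be the variety, the Lefschetz character and the Lusztig induction attached to $\L^r\leq\P^r$ in $(\H,F')$.

\emph{Step 1: the congruence holds with $\R'$ in place of $\hR_\L^\G$.} Put $\Gamma=\G^F\times\L^F$ and $\wh\Gamma=\G^{F^r}\times\L^{F^r}$. The automorphism $\tau$ acts on $Y'$, and its fixed points form the diagonal copy of $Y$. In particular, $\Lambda'$ extends to a Lefschetz character of $\wh\Gamma\rtimes\langle\tau\rangle$. Let $\gamma\in\Gamma$ have $p'$-part $s$ and $p$-part $u$. Then $\gamma\tau$ has $p'$-part $s\tau$. Since $s$ and $\tau$ commute and have coprime orders, $(Y')^{s\tau}=Y^s$. By the fixed point formula \cite[Theorem 3.2]{DL76}, both $\Lambda'(\gamma\tau)$ and $\Lambda(\gamma)$ equal the Lefschetz number of $u$ on $Y^s$.

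Lefschetz numbers are integers \cite[Proposition 3.3]{DL76}, and $\gamma$ is the $r'$-part of $\gamma\tau$. Therefore $\Lambda'(\gamma)\equiv\Lambda'(\gamma\tau)=\Lambda(\gamma)\pmod r$. As $r\nmid|\Gamma|$, we deduce that $\Lambda'|_\Gamma\equiv\Lambda$ modulo $r\mathbb Z\irr(\Gamma)$.

On the other hand, $\Lambda'$ is a $\sigma$-invariant virtual character of $\wh\Gamma$. Its non-invariant constituents fall into $\sigma$-orbits of length $r$, and the members of an orbit have the same multiplicity and the same restriction to $\Gamma$. Thus (G1) gives $\langle\Lambda,\xi\rangle\equiv\delta_\xi\langle\Lambda',\wh\xi\rangle\pmod r$ for all $\xi\in\irr(\Gamma)$. Now take $\xi=\chi\otimes\overline\lambda$ and use \eqref{eq:Lef}.

\emph{Step 2: the case of a maximal torus $\L=\T$.} By (R1), we may compute $\R'$ using the Borel subgroup of $\H$ with unipotent radical $F(\U)\times\dots\times F^r(\U)$. For a point $h=(g_1,\dots,g_r)$ of the corresponding variety, write $h^{-1}F'(h)=(u_1,\dots,u_r)$. Then $g_r^{-1}F^r(g_r)=u_rF(u_{r-1})\cdots F^{r-1}(u_1)$. So $h\mapsto(g_r,u_1,\dots,u_{r-1})$ is an isomorphism of this variety onto
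\[\{g\in\G\mid g^{-1}F^r(g)\in F^r(\U)\}\times F(\U)\times\dots\times F^{r-1}(\U).\]
The projection to the first factor is $\wh\Gamma$-equivariant and its fibres are affine spaces, so it preserves the Lefschetz character. Hence $\R'=\hR_\T^\G$, which proves the congruence for tori.

Now choose $(\T,\theta)$ such that $\chi$ occurs in $\R_\T^\G(\theta)$. The multiplicity is prime to $r$ by admissibility, so $\wh\chi$ occurs in $\R'(\wh\theta)=\hR_\T^\G(\wh\theta)$. The $\sigma$-invariant linear characters of $\T^{F^r}$ form a group of order $|\T^F|$, so $\wh\theta$ has order prime to $\ell$. Thus $\wh\chi$ lies both in $\E(\G^{F^r},\ell')$ and in $\E(\H^{F'},\ell')$.

\emph{Step 3: the case of an $e$-split Levi subgroup $\L$.} Let $y\in\L^{F^r}$. By Lemma \ref{lem:regular} for $(\G,F^r)$, there is $z\in Z_\L$ with $\C_\G(zy_\ell)\leq\L$. The centraliser of $zy_\ell$ in $\H$ is $\prod_iF^i(\C_\G(zy_\ell))$, which lies in $\L^r$. Applying (R5) and (R3) to $(\H,F')$, we get ${}^*\R'(\wh\chi)(y)={}^*\R'(\wh\chi)(zy)=\wh\chi(zy)$. By \eqref{eq:value}, this equals $\shR_\L^\G(\wh\chi)(y)$. Hence ${}^*\R'(\wh\chi)=\shR_\L^\G(\wh\chi)$, and Step 1 completes the proof.
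\end{proof}

\begin{cor}\label{cor:transfer}
Let $\chi\in\irr(\G^F)$. The degree polynomial of $\wh\chi$ with respect to $F^r$ is $\delta_\chi D_\chi$, so that $\wh\chi(1)=\delta_\chi D_\chi(q^r)$. Moreover, the following are equivalent:
\begin{enumerate}
\item $\chi$ is $e$-cuspidal;
\item $\chi$ satisfies {\rm(U)};
\item $\wh\chi$ is $e$-cuspidal.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\T$ be an $F$-stable maximal torus, $V=\N_\G(\T)^{F^r}/\T^{F^r}$ and $f=\shR_\T^\G(\wh\chi)$. Let $\eta$ run over representatives of the $V$-orbits on $\irr(\T^{F^r})$. By (R1), the characters $\hR_\T^\G(\eta)$ are pairwise orthogonal, and the scalar square of $\hR_\T^\G(\eta)$ is $|V_\eta|$. Bessel's inequality gives
\[\langle f,f\rangle=|V|\sum_\eta\frac{\langle\hR_\T^\G(\eta),\wh\chi\rangle^2}{|V_\eta|}\leq|V|\leq|W|.\]
So the $\sigma$-invariant virtual character $f$ has fewer than $r$ constituents, and all of them are $\sigma$-invariant. Their multiplicities have absolute value at most $|W|$. Proposition \ref{prop:congruence} now shows that
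\[\shR_\T^\G(\wh\chi)=\delta_\chi\sum_{\theta\in\irr(\T^F)}\langle\sR_\T^\G(\chi),\theta\rangle\,\wh\theta.\]
In view of Lemma \ref{lem:tori}, this proves the statement on degree polynomials. It also shows that $\chi$ satisfies (U) if and only if $\wh\chi$ does.

We know that (i) implies (ii). If (ii) holds, then $\wh\chi\in\E(\G^{F^r},\ell')$ satisfies (U), and (iii) follows from Lemma \ref{lem:central}. If (iii) holds and $\L<\G$ is $e$-split, then Proposition \ref{prop:congruence} gives $\langle\R_\L^\G(\lambda),\chi\rangle=0$ for all $\lambda\in\irr(\L^F)$. This is (i).
\end{proof}

\section{A criterion for an orbit space to be a cone}\label{sec:cone}

The hypotheses below are those of Bux's contractibility criterion \cite[Corollary 13]{Bux99}, which is the tool used in \cite{RosW}. For finite posets, a direct argument gives a stronger conclusion. We identify complexes with their geometric realisations, and we regard a point as the cone over the empty space.

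\begin{lem}\label{lem:cone}
Let a finite group $G$ act on a finite non-empty poset $\CP$. Let $\CP_0$ be the set of minimal elements and $\CP_+=\CP\setminus\CP_0$. Suppose that $G$ is transitive on $\CP_0$. Suppose also that, for every non-empty chain $\mathfrak c$ in $\CP_+$, the stabiliser $G_{\mathfrak c}$ is transitive on the elements of $\CP_0$ lying below the least element of $\mathfrak c$. Then $\Delta(\CP)/G$ is homeomorphic to the cone over $\Delta(\CP_+)/G$.
\end{lem}

\begin{proof}
Let $\mathcal Q$ be obtained from $\CP_+$ by adding a $G$-fixed least element $0$. Then $\Delta(\mathcal Q)/G$ is the cone over $\Delta(\CP_+)/G$. Sending $\CP_0$ to $0$ and fixing $\CP_+$ defines a surjective $G$-equivariant simplicial map $\pi:\Delta(\CP)\to\Delta(\mathcal Q)$. We claim that each fibre of $\pi$ lies in one $G$-orbit.

A chain contains at most one element of $\CP_0$. The fibre over a point of $\Delta(\CP_+)$ is a single point, and the fibre over $0$ is $\CP_0$. Any other point has the form $t\cdot0+(1-t)y$, where $0<t<1$ and $y$ is interior to the simplex of a chain $\mathfrak c$ in $\CP_+$. Its fibre consists of the points $tv+(1-t)y$ with $v\in\CP_0$ below $\mathfrak c$. The group $G_{\mathfrak c}$ preserves the order of $\mathfrak c$, so it fixes $y$, and it permutes these points transitively. This proves the claim.

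Thus $\pi$ induces a continuous bijection $\Delta(\CP)/G\to\Delta(\mathcal Q)/G$. Both spaces are compact and Hausdorff, so it is a homeomorphism.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We keep an admissible prime $r$, the prime $\ell$, and the notation of Section \ref{sec:base}. The results of Section \ref{sec:large} will always be applied to $(\G,F^r)$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since the poset of $e$-pairs is finite, there is an $e$-cuspidal pair $(\L,\lambda)\ll_e(\G,\chi)$. If $(\K,\kappa)\leq_e(\M,\mu)$ are $e$-pairs of $(\G,F)$, then the corresponding multiplicity is prime to $r$ by admissibility. Proposition \ref{prop:congruence}, applied to $\M$, then gives $(\K,\wh\kappa)\leq_e(\M,\wh\mu)$. It follows that $(\L,\wh\lambda)\ll_e(\G,\wh\chi)$. Moreover, $(\L,\wh\lambda)$ is $e$-cuspidal by Corollary \ref{cor:transfer}, and $\wh\chi\in\E(\G^{F^r},\ell')$.

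Let $(\L',\lambda')\ll_e(\G,\chi)$ be another $e$-cuspidal pair. By Proposition \ref{prop:large} (i), the pairs $(\L,\wh\lambda)$ and $(\L',\wh{\lambda'})$ lie in the same $\G^{F^r}$-orbit. Let $\sigma$ act on pairs by $(\K,\kappa)\mapsto(F(\K),\kappa\circ\sigma^{-1})$. This action is compatible with conjugation and fixes both of our pairs, so it preserves their orbit. By (G2), some $g\in\G^F$ conjugates $(\L,\wh\lambda)$ to $(\L',\wh{\lambda'})$. Conjugation by $g$ commutes with $\sigma$, and hence with the Glauberman correspondence. So $g$ conjugates $(\L,\lambda)$ to $(\L',\lambda')$, which proves (i).

By Proposition \ref{prop:large} (iii), the integer $\langle\hR_\L^\G(\wh\lambda),\wh\chi\rangle$ is non-zero and has absolute value at most $2|W|$. Proposition \ref{prop:congruence} shows that it equals $\pm\langle\R_\L^\G(\lambda),\chi\rangle$, for every choice of parabolic subgroup. This proves (ii). The last statement of the theorem is the conjunction of (i) and (ii).
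\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We verify the hypotheses of Lemma \ref{lem:cone} for $\CP=\CL_e^\star(\chi)$, arguing as in \cite[Section 5]{RosW}. The poset is non-empty because $\chi$ is not $e$-cuspidal. Its minimal elements are the $e$-cuspidal pairs $(\L,\lambda)\ll_e(\G,\chi)$, and $\G^F$ is transitive on them by Theorem \ref{thm:B} (i).

Let $\mathfrak c$ be a chain in $\CP_+$ with least element $(\M,\mu)$. For each $(\K,\kappa)$ in $\mathfrak c$ we have $\M^F\leq\K^F$, so $\M^F$ stabilises $\mathfrak c$. By Theorem \ref{thm:B} (i) for $\M$, the group $\M^F$ is transitive on the minimal elements of $\CP$ below $(\M,\mu)$. Hence $\Delta(\CL_e^\star(\chi))/\G^F$ is a cone, whose apex is the class of $e$-cuspidal pairs below $(\G,\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Corollary \ref{cor:transfer}, a character is $e$-cuspidal if and only if it satisfies (U). As recalled at the end of Section \ref{sec:DL}, the latter is equivalent to $e$-Jordan-cuspidality.
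\end{proof}

For the remaining two statements we use the Mackey formula for $(\G,F^r)$. It holds by the theorem of Bonnaf\'e and Michel \cite{BM11}, because $q^r>2$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Set $m_\psi=\langle\R_\L^\G(\lambda),\psi\rangle$ for $\psi\in\irr(\G^F)$, and let $\wh V=\N_{\G^{F^r}}(\L,\wh\lambda)/\L^{F^r}$. Since $|\wh V|\leq|W|<r$, the automorphism $\sigma$ acts trivially on $\wh V$. Each coset in $\wh V$ has cardinality prime to $r$, so it contains a $\sigma$-fixed element. Hence $\wh V\cong W_\G(\L,\lambda)$.

The intersection of two $e$-split Levi subgroups with a common maximal torus is $e$-split. As $\wh\lambda$ is $e$-cuspidal, the Mackey formula shows that $\hR_\L^\G(\wh\lambda)$ has scalar square $|\wh V|\leq|W|$. This virtual character is $\sigma$-invariant and has fewer than $r$ constituents, so all of them are $\sigma$-invariant. Proposition \ref{prop:congruence} then yields
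\begin{equation}\label{eq:lift}
\hR_\L^\G(\wh\lambda)=\delta_\lambda\sum_\psi m_\psi\delta_\psi\wh\psi,\qquad\text{and so}\qquad\sum_\psi m_\psi^2=|W_\G(\L,\lambda)|.
\end{equation}
Evaluate the first identity at $1$, using (R2), Lemma \ref{lem:tori} and Corollary \ref{cor:transfer}. We find that
\begin{equation}\label{eq:degrees}
\sum_\psi m_\psi D_\psi=\varepsilon_\G\varepsilon_\L\frac{P_\G}{P_\L}D_\lambda
\end{equation}
holds at $x=q^r$. There are infinitely many admissible primes $r$, so \eqref{eq:degrees} is an identity of polynomials.

Now let $\psi\in\E(\G^F,(\L,\lambda))$ and consider
\[h=\frac{m_\chi D_\psi}{m_\psi D_\chi}-1\in\mathbb Q(x).\]
Write $h=h_1/h_2$, where $h_1,h_2\in\mathbb Z[x]$ are coprime in $\mathbb Q[x]$. By \eqref{eq:lift}, Corollary \ref{cor:transfer} and Proposition \ref{prop:large} (ii), the numbers
\[\frac{|\G^{F^r}:Z_\L|\,m_\chi}{D_\chi(q^r)}\qquad\text{and}\qquad\frac{|\G^{F^r}:Z_\L|\,m_\psi}{D_\psi(q^r)}\]
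are integers prime to $\ell$ and congruent modulo $\ell$. Their quotient is $h(q^r)+1$, so $\ell$ divides $h_1(q^r)$. It also divides $\Phi_e(q^r)$.

If $\Phi_e$ did not divide $h_1$, then the ideal of $\mathbb Z[x]$ generated by these two polynomials would contain a non-zero integer. This integer is independent of $r$ and would be divisible by $\ell>r$, which is impossible for large $r$. Therefore $h(\zeta)=0$, that is, $(D_\psi/D_\chi)(\zeta)=m_\psi/m_\chi$. Dividing \eqref{eq:degrees} by $D_\chi$ and evaluating at $\zeta$, we obtain
\[\varepsilon_\G\varepsilon_\L\frac{P_\G D_\lambda}{P_\L D_\chi}(\zeta)=\sum_\psi\frac{m_\psi^2}{m_\chi}=\frac{|W_\G(\L,\lambda)|}{m_\chi},\]
which is the required formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
Let $b=\bl(\wh\lambda)$ and let $B$ be the $\ell$-block of $\G^{F^r}$ induced from $b$. By \eqref{eq:lift} and Proposition \ref{prop:large} (ii), the map $\psi\mapsto\wh\psi$ is a bijection from $\E(\G^F,(\L,\lambda))$ to $\irr(B)\cap\E(\G^{F^r},\ell')$. The prime $\ell$ is good for $\G$ and does not divide $|\Z(\G):\Z^\circ(\G)|$. Under these conditions, $\E(\G^{F^r},\ell')$ restricts to a basic set of Brauer characters, by a theorem of Geck and Hiss (see \cite[Theorem 14.4]{CE04}). So $|\E(\G^F,(\L,\lambda))|$ is the number of irreducible Brauer characters of $B$. By assumption, this is the number of conjugacy classes of $B$-weights.

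The defect group $Z_\L$ of $B$ is abelian, so every $B$-weight is conjugate to one with subgroup $Z_\L$. The normaliser of $Z_\L$ in $\G^{F^r}$ is $\wh N=\N_\G(\L)^{F^r}$. As $(Z_\L,b)$ is a maximal $B$-Brauer pair, the classes of $B$-weights correspond to the characters of defect zero of $\wh N/Z_\L$ whose block in $\wh N$ covers $b$. By Proposition \ref{prop:large} (i), and since $\ell\nmid|\wh N:\L^{F^r}|$, these are exactly the characters in $\irr(\wh N\mid\wh\lambda)$.

This set is $\sigma$-stable and has at most $|W|<r$ elements, so all its members are $\sigma$-invariant. Finally, a character $\xi\in\irr(\N_\G(\L)^F)$ lies over $\lambda$ if and only if $\wh\xi$ lies over $\wh\lambda$ \cite[Theorem 13.29]{Isa76}. Hence $|\irr(\wh N\mid\wh\lambda)|=|\irr(\N_\G(\L)^F\mid\lambda)|$.
\end{proof}

\end{document}
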